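\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bfseries\scshape On the iterations of permutable entire functions:\\ the Julia--Fatou--Ritt theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that any two permutable transcendental entire functions $f$ and $g$ have iterates which differ by a constant: $f^m=g^n+c$. If $c\ne0$, then both functions commute with $z\mapsto z+c$. No assumption is made on growth or on singular values. The proof combines a theorem of value distribution, on many solutions of $G(x_0)=\dots=G(x_N)$, with the fact that transcendental entire functions cannot form an iteration semigroup with two incommensurable times.
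\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:} 37F10, 30D05, 30D35.

\medskip\noindent{\bf Keywords:} Entire function; permutable functions; common iterate; Julia set; right factor; Wronskian.

\section{Introduction and Main Results}

Value distribution theory finds small regions in which a function takes almost all values, while iteration theory finds regions in which all iterates are well behaved. Zheng and Ding \cite{ZD} compared the two pictures for a single function, relating its filling disks and singular directions to its Fatou and Julia sets. The same comparison lies behind a classical problem on two functions. If $g$ commutes with $f$ and sends a point of the Fatou set of $f$ to the Julia set of $f$, then $g$ must take almost all values on small sets along the $f$-orbit of that point. It is hard to rule this out, because little is known about the way in which two commuting functions are related. In this paper we determine that relation.

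We fix some notation. For an entire function $f$, we write $f^n$ for the $n$-th iterate, and $F(f)$, $J(f)$, $I(f)$ for the Fatou, Julia and escaping sets. The maximum modulus is $M(r,f)$, and $M^k(r,f)$ is the $k$-th iterate of $r\mapsto M(r,f)$. Disks are denoted by $D(z,r)$, the unit disk by $\D$, and $\lambda B$ is the disk concentric with $B$ and $\lambda$ times as large. Two functions are \emph{permutable}, or \emph{commute}, if $f\circ g=g\circ f$.

Julia \cite{Julia}, Fatou \cite{Fatou} and Ritt \cite{Ritt23} proved that two permutable rational functions of degree at least two have a common iterate, unless they are conjugate to power, Chebyshev or Latt\`es maps. See also \cite{Er}, and \cite{Pak} for semiconjugacies. The corresponding problem for entire functions goes back to Baker \cite{Ba58,Ba62}. He showed that only countably many entire functions commute with a given transcendental $f$, and he found them when $f$ is an exponential function. Other explicit families were treated by Zheng and Zhou \cite{ZZ} and by many others; see the survey \cite{Ku}. The closest general result is due to Ng \cite{Ng}.

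\begin{lettertheorem}
Let $f$ be a transcendental entire function which is left prime in the entire sense and is not a periodic function of a polynomial. Suppose that $f$ has at least two critical points, that their multiplicities are bounded, and that only finitely many of them lie over each critical value. Then every nonlinear entire function permutable with $f$ has the form $af^n+b$, where $a$ is a root of unity.
\end{lettertheorem}

For general functions, most work has concerned Baker's weaker question \cite{Ba84} whether $J(f)=J(g)$. Bergweiler and Hinkkanen \cite{BH} proved this when neither function has a fast escaping wandering domain, and Benini, Rippon and Stallard \cite{BRS} allowed multiply connected ones. Our main result is the analogue of the Julia--Fatou--Ritt theorem for all transcendental entire functions.

\begin{theorem}\label{main}
Let $f$ and $g$ be permutable transcendental entire functions. Then there exist integers $m,n\ge1$ and $c\in\C$ such that
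$$f^m=g^n+c,\qquad f(z+c)=f(z)+c,\qquad g(z+c)=g(z)+c .$$
\end{theorem}

The constant cannot be omitted: $z+\sin z$ and $z+2\pi+\sin z$ commute and have no common iterate.

\begin{corollary}\label{cor}
Let $f$ and $g$ be as in Theorem \ref{main}. If $f'$ is not periodic, then $f$ and $g$ have a common iterate, and hence the same periodic points and the same escaping set. In all cases $J(f)=J(g)$, and suitable iterates of $f$ and $g$ have the same Julia directions and the same Borel directions.
\end{corollary}

Theorem \ref{main} comes from a Euclidean algorithm for composition. The next theorem supplies the division.

\begin{theorem}\label{division}
For every transcendental entire function $f$ there is an integer $L$ with the following property. If an entire function $u$ commutes with $f$ and $M(r,u)\ge M(r,f^L)$ for all large $r$, then $u=u_1\circ f$ with $u_1$ entire.
\end{theorem}

The following theorem shows that the algorithm stops.

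\begin{theorem}\label{cascade}
Let $\theta>0$ be irrational. There is no family of transcendental entire functions $h_s$, indexed by the positive $s\in\Z+\theta\Z$, such that $h_s\circ h_t=h_{s+t}$.
\end{theorem}

Families of this kind, defined on proper subsets of the plane, occur in the renormalization theory of Dudko and Lyubich \cite{DL}.

Theorem \ref{division} rests on a result of value distribution. A function $x$ holomorphic in $\D$ has \emph{infinite order} if $\limsup_{r\to1}\log^+\log^+M(r,x)/\log\frac1{1-r}=\infty$.

\begin{theorem}\label{dep}
There is an absolute constant $N$ with the following property. Let $G$ be a nonconstant entire function, and let $x_0,\dots,x_N$ be distinct holomorphic functions in $\D$ with
$$G\circ x_0=G\circ x_1=\dots=G\circ x_N .$$
If one of the $x_j$ has infinite order, then $x_0$ and $x_1$ are algebraically dependent over $\C$.
\end{theorem}

The same conclusion holds for nonconstant entire $x_j$, as we see by composing them with $\exp\exp\frac1{1-t}$.

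Several ideas in the proofs have a history. The use of subharmonic limits follows Eremenko and Sodin \cite{ES}. Commutators of maps close to the identity are a standard tool; see Ghys \cite{Gh}. Right factors are obtained from analytic equivalence relations as in \cite{ER,Ng}. Lemma \ref{alg} is in the spirit of the work of Baker and Gross \cite{BG} and Lysenko \cite{Ly} on the equation $G\circ p=G\circ q$ with polynomials $p,q$.

We shall often use the following covering property. For a bounded domain $V$ and a nonconstant $u$ holomorphic near $\overline V$, let $u[V]$ be the simply connected domain obtained by filling the holes of $u(V)$. For entire functions, $(u\circ v)[V]=u[v[V]]$. Put $\osc(r)=\max_{|\zeta-z|\le r}|u(\zeta)-u(z)|$. Subordination to the Riemann map and Koebe's theorems give
\begin{equation}\label{koebe}
u[D(z,2r)]\supset D\big(u(z),\osc(r)/8\big).
\end{equation}
In particular we have P\'olya's inequality $M(2r,v\circ u)\ge M(M(r,u)/10,v)$ for large $r$. For transcendental $f$ it gives, by induction,
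\begin{equation}\label{polya}
M(r,f^k)\le M^k(r,f)\le M(r,f^{k+1})\qquad\text{for large } r.
\end{equation}

\section{Proof of Theorem \ref{dep}}

\subsection{Some Lemmas}

A sequence of subharmonic functions which is locally bounded above has a subsequence which either tends to $-\infty$ locally uniformly, or converges in $L^1_{loc}$, together with its gradients, to a subharmonic function \cite[Theorems 3.2.12, 3.2.13]{Ho}. We also use that two functions in $W^{1,1}_{loc}$ have the same gradient almost everywhere on the set where they agree.

\begin{lemma}\label{locexp}
Let $T_n\to\infty$, let $F_n$ be holomorphic in $\D$, and let $T_n^{-1}\log|F_n|$ converge in $L^1_{loc}$ to a subharmonic function $u$. Put $a=2\partial u$. Along a subsequence we have, for almost every $t$,
$$T_n^{-1}\log|F_n(t)|\to u(t),\qquad F_n(t+s/T_n)/F_n(t)\to e^{a(t)s}$$
locally uniformly in $s\in\C$.
\end{lemma}

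\begin{proof}
We have $a_n:=F_n'/(T_nF_n)\to a$ in $L^1_{loc}$. Fix $K$. On a compact set $F_n$ has $O(T_n)$ zeros, so the points within $2K/T_n$ of a zero have measure $O(1/T_n)$. For the other $t$, the maximum of $|a_n-a(t)|$ on $D(t,K/T_n)$ is at most four times its mean on $D(t,2K/T_n)$. As a function of $t$, this mean tends to $0$ in $L^1_{loc}$. Take a diagonal subsequence and integrate.
\end{proof}

Put $\Delta=D(0,4/5)$. Let $T\ge3$, and let $\mathcal P$ be a finite family of holomorphic functions bounded by $1$ in $\D$. For $t\in\Delta$, let $\Omega(t)$ be the square root of the Gram determinant of the functions $s\mapsto y(t+s/T^2)$, $y\in\mathcal P$, in the Hardy space $H^2(\D)$. Define
$$\delta(\mathcal P)=\frac1T\int_\Delta\log\frac1{\Omega(t)}\,dA(t).$$
By the Hadamard--Fischer inequality, $\delta\ge0$ and $\delta$ is superadditive on disjoint families. Now consider a sequence of families with $m$ members, and $T\to\infty$. Suppose that for every $t$ in a set $E\subset\Delta$ the members are eventually within $e^{-dT}$, on $D(t,T^{-2})$, of a space of dimension at most $k$. Then $\Omega(t)\le2^me^{-(m-k)dT}$, and Fatou's lemma gives
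\begin{equation}\label{rank}
\liminf\delta(\mathcal P)\ge(m-k)\,d\,|E| .
\end{equation}

\begin{lemma}\label{box}
There is an absolute constant $C_*$ with the following property. Let $x_0,\dots,x_N$ be holomorphic in $\D$, one of them of infinite order. For $1\le i\le n$, let $\mathcal P_i$ be a linearly independent family of $m_i$ monomials in the $x_j$ of degree at most $d_i$, where $d_i\ge1$. Then there are arbitrarily large $T$ and holomorphic maps $\sigma:\D\to\D$ such that, after each $x_j$ is replaced by $e^{-T}x_j\circ\sigma$,
$$|x_j|\le1,\qquad \int_\Delta|\nabla U|\,dA\ge\frac1{C_*},\qquad \delta(\mathcal P_i)\le C_*2^id_im_i ,$$
where $U=\max\{-1,\,T^{-1}\log\max_j|x_j|\}$.
\end{lemma}

\begin{proof}
Put $V(\tau)=\log^+\max_j|x_j(e^\tau)|$. Its mean $\mu(s)$ over the line $\re\tau=s<0$ is increasing and convex. Define $s_k$ by $\mu(s_k)=2^k$ and put $\rho_k=s_{k+1}-s_k$. By convexity, $\rho_{k+1}\le2\rho_k$. Since the order is infinite, the sequence $(3/2)^k\rho_k$ is unbounded. Take a large $k$ for which its term of index $k+1$ exceeds all earlier terms, and put $\rho=\rho_k$. Then $\rho_{k+1}\ge2\rho/3$ and $\log(1/\rho)=O(k)$.

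For real $y$ and $t\in\D$ put $\tau_y(t)=s_k+\rho/2+iy+0.9\rho t$ and $\sigma_y=\exp\tau_y$. Let $W_{i,y}$ be the Wronskian of the members of $\mathcal P_i$ composed with $\sigma_y$, and set
$$T(y)=2^k+\sup_\D V\circ\tau_y,\qquad b(y)=\int_\Delta|\nabla(V\circ\tau_y)|\,dA,$$
$$w_i(y)=\int_\Delta\big(2d_im_iT(y)-\log|W_{i,y}|\big)\,dA .$$
We estimate their means over $y\in[0,2\pi]$, with absolute constants $C$. The submean inequality and $\mu(s_k+3\rho/2)\le2^{k+2}$ show that $T$ has mean at most $C2^k$. The disk $\tau_y(\Delta)$ contains a square of side $\rho$ with sides on $\re\tau=s_k$ and $\re\tau=s_{k+1}$, so $b$ has mean at least $2^k$. The Wronskian of $\mathcal P_i$ is a fixed nonzero function, so the circular means of its logarithm are bounded below near $\partial\D$. The change of variable contributes $O(k)$. Hence $w_i$ has mean at most $Cd_im_i2^k$ for large $k$.

The Wronskian of $m$ functions is at most $C(m)T^{m^2}\Omega$ in modulus. So with $T=T(y)$ and $\sigma=\sigma_y$ we have $0\le T\delta(\mathcal P_i)\le w_i(y)$. By the estimates of the means, some $y$ satisfies
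$$T(y)+\sum_i\frac{w_i(y)}{2^id_im_i}\le Cb(y).$$
Since $V\circ\tau_y$ is subharmonic with values in $[0,T(y)]$, we also have $b(y)\le CT(y)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lattice}
Let $B\ge1$, $|s|\le B$ and $4B\delta<1$. Let $H$ be nonconstant and holomorphic in $D(0,8B)$. Suppose that $\varphi,\psi$ are holomorphic in $D(0,6B)$ and satisfy there
$$H\circ\varphi=H\circ\psi=H,\qquad|\varphi(z)-z-1|\le\delta,\qquad|\psi(z)-z-s|\le\delta .$$
Then $|\im s|\le4B\delta$.
\end{lemma}

\begin{proof}
Using $\varphi,\psi$ and Rouch\'e's theorem, we can move a point of $D(0,4.5B)$ by $\pm1$ or $\pm s$, with error at most $\delta$, without changing the value of $H$. Start where $|H|$ is maximal on the square $[-2B,2B]^2$. Make one step $\pm s$ towards the real axis and at most $B+2$ steps $\pm1$ towards the imaginary axis. If $|\im s|>4B\delta$, we arrive in the interior of the square. This contradicts the maximum principle.
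\end{proof}

In the next three lemmas all objects depend on an index $n\to\infty$, which we suppress, except for the zero-free entire functions $v,v_1,v_2$. Let $H(\zeta)=G(e^\zeta)$, where $G=G_n$ is entire and nonconstant. A \emph{symmetry} is a holomorphic map $\varphi$, defined on disks which exhaust $\C$, with $H\circ\varphi=H$. An example is $\tau(\zeta)=\zeta+2\pi i$. The symbols $o$ and $O$ are locally uniform in $\zeta$.

\begin{lemma}\label{parallel}
Let $\chi_l=\zeta+\varepsilon_lv_l(\zeta)(1+o(1))$, $l=1,2$, be symmetries, where $0<\varepsilon_l\to0$. Then $v_2/v_1$ is a real constant.
\end{lemma}

\begin{proof}
Along a subsequence we may assume $\varepsilon_2\le\varepsilon_1$. After replacing $\chi_2$ by an iterate, we may assume $\varepsilon_2/\varepsilon_1\to\rho\in[\frac12,1]$. In the coordinate $(\zeta-\zeta_0)/(\varepsilon_1v_1(\zeta_0))$ the two maps tend to the translations by $1$ and by $\rho v_2(\zeta_0)/v_1(\zeta_0)$. By Lemma \ref{lattice} the last number is real, for every $\zeta_0$.
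\end{proof}

\begin{lemma}\label{fatou}
Let $\omega=\zeta+\varepsilon v(\zeta)(1+o(1))$ be a symmetry, where $0\ne\varepsilon\to0$. Put $L=1/|\varepsilon|$ and fix $k\ge1$. There is a holomorphic function $\xi$ with $\varepsilon v\xi'\to1$ such that:
\begin{enumerate}
\item[(a)] $\xi\circ\omega=\xi+1+O(L^{-k})$;
\item[(b)] every symmetry $\chi=\zeta+O(L^{-3/4})$ satisfies $\xi\circ\chi=\xi+s+O(L^{-k})$;
\item[(c)] every symmetry $\psi$ which tends to a translation satisfies $\xi\circ\psi=\mu\xi+b+O(L^{-k})$.
\end{enumerate}
Here $s,\mu,b$ do not depend on $\zeta$.
\end{lemma}

\begin{proof}
As $k$ is arbitrary, we may lose fixed powers of $L$. Start with $\xi'=1/(\varepsilon v)$, so that $\xi\circ\omega-\xi=1+e$ with $e=o(1)$. Replacing $\xi'$ by $\xi'/(1+e)$ replaces $e$ by $O(L^{-1}\sup|e'|)$. By Cauchy's estimate, $k$ such steps give (a).

For (b), put $\sigma=\xi\circ\chi-\xi=O(L^{1/4})$. Apply Lemma \ref{lattice} near each point, in the local coordinate $\xi$, with $B$ a constant multiple of $L^{1/4}$. This gives
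$$|\im\sigma|\le CL^{-1/2}\sup|\sigma'|+O(L^{1/4-k}).$$
Now $\sigma'$ is bounded by a constant times the maximum of $|\im\sigma|$ on a larger disk. Using this finitely many times, we get $\sigma'=O(L^{1/4-k})$.

For (c), apply (b) to $\chi=\psi^{-1}\circ\omega\circ\psi$. Here $|s|\asymp1$ and $|\chi(\zeta)-\zeta|\asymp L^{-1}$. The function $y=\xi\circ\psi-\xi/s$ satisfies $y\circ\chi-y=O(L^{-k})$, so $|y'|\le CL^{-1}\sup|y''|+O(L^{1-k})$. Repeated use of Cauchy's estimate gives $y'=O(L^{1-k})$.
\end{proof}

\begin{lemma}\label{comm}
Let $\varphi$ be a symmetry which tends to a vertical translation. Then $\chi=\varphi^{-1}\circ\tau^{-1}\circ\varphi\circ\tau$ cannot have the form $\zeta+\varepsilon(1+o(1))$ with $0\ne\varepsilon\to0$.
\end{lemma}

\begin{proof}
Suppose it has. The maximum of $|H|$ on a vertical line increases strictly from left to right. Hence $\re\varepsilon=o(|\varepsilon|)$, for otherwise an iterate of $\chi^{\pm1}$ would move a maximum point to the left. By Lemma \ref{fatou}(a) there is a coordinate $z=\zeta+o(1)$ in which $\chi=z\pm i|\varepsilon|+O(|\varepsilon|^3)$.

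Take $\sigma$ in a bounded interval and $K$ large. Let $a$ be a maximum point of $|H|$ on the rectangle $Q=[\sigma-1,\sigma]\times[-K,K]$ in this coordinate. By the monotonicity, $\re a>\sigma-\frac12$. No image of $a$ under symmetries lies in the interior of $Q$. So the part of its $\chi$-orbit with $|\im z|\le K$ runs along the right side of $Q$, at distance $O(|\varepsilon|^2)$, with gaps $O(|\varepsilon|)$.

Let $\psi$ be one of $\varphi^{\pm1},\tau^{\pm1}$. Then $\re\psi\ge\sigma$ at those orbit points which are not near the top or bottom of $Q$. Since $\psi'\to1$, we obtain $\re(\psi(z)-z)\ge-o(|\varepsilon|)$ locally uniformly. The same inequality for $\psi^{-1}$ gives $\re(\psi(z)-z)=o(|\varepsilon|)$. Thus $\varphi$ and $\tau$ are translations in $z$ up to $o(|\varepsilon|)$, and $\chi=z+o(|\varepsilon|)$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{dep}}

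Suppose that for every $n$ there is a counterexample with $N=N_n\to\infty$. We suppress the index $n$ and pass to subsequences freely.

\medskip\noindent{\bf Step 1. Passage to the limit.}
Let $\mathcal P_1\subset\{x_2,\dots,x_N\}$ be a basis of the span of these functions. We may assume that either
\begin{center}
(I) $m_1=\#\mathcal P_1\to\infty$,\qquad or\qquad (II) $m_1$ is constant.
\end{center}
For $2\le i\le n$ and $\nu=4^i$, the family $\mathcal P_i=\{x_0^ax_1^b:0\le a,b<\nu\}$ is linearly independent. Apply Lemma \ref{box} with $T=T_n\to\infty$, rescaling $G$ accordingly. We get functions $U_n$, and for each $i\ge2$
\begin{equation}\label{upper}
\delta(\mathcal P_i)\le2C_*\nu^{7/2}.
\end{equation}

In case (I), remove from $\mathcal P_1$ a maximal disjoint collection of subsets $I$ with $\delta(I)>4C_*\#I$. By superadditivity at least half of $\mathcal P_1$ remains. We keep only these functions, besides $x_0,x_1$. Every set $I$ of them satisfies
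\begin{equation}\label{upper2}
\delta(I)\le4C_*\#I .
\end{equation}
In case (II), each difference $x_i-x_j$ with $2\le i<j$ can be exchanged into the basis. So $\delta(\{(x_i-x_j)/2\})\le\delta(\mathcal P_1)+1$ if $T_n$ was taken large enough.

The subharmonic functions bounded above by $1$, together with $-\infty$, form a compact metrizable space. By Ramsey's theorem we may discard and relabel functions $x_j$, $j\ge2$, keeping a number which tends to infinity, so that
$$T^{-1}\log|x_i-x_j|\to u_*\qquad\text{for all }2\le i<j,$$
with one and the same limit $u_*$. The bounds on $\delta$ show that $u_*\not\equiv-\infty$. We may also assume that $U_n\to U$ and $T^{-1}\log|x_j|\to u_j$ for every $j$. The set $E=\{t\in\Delta:\nabla U(t)\ne0\}$ has positive measure.

For almost every $t\in E$ and large $n$, one of the original functions, say $x$, satisfies $T^{-1}\log|x(t)|=U_n(t)$ and $|x'(t)/x(t)|\ge c(t)T$ with $c(t)>0$. By \eqref{koebe}, $x[D(t,K/T)]\supset D(0,|x(t)|)$ for some $K=K(t)$. Since $G\circ x=G\circ x_j$, the maximum principle gives $\sup_{D(t,K/T)}|x_j|\ge|x(t)|$. Hence $u_j\not\equiv-\infty$, and by Lemma \ref{locexp}, $u_j=U$ almost everywhere on $E$.

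From now on $t$ is a point of $E$ outside a suitable null set, and $a=2\partial U(t)\ne0$. We have $x_j(t+s/T)=x_j(t)e^{as}(1+o(1))$ for all $j$. Use the coordinate
$$\zeta=\log\frac{x_0(t+s/T)}{x_0(t)}=as+o(1),$$
and put $H(\zeta)=G(x_0(t)e^\zeta)$. Each $x_j$ covers the circle of radius $|x_j(t)|$ on an arc on which every $|x_i|$ is asymptotically constant. Comparing maxima of $|G|$, we get $|x_j(t)/x_0(t)|\to1$. So the maps $\varphi_j=\log(x_j/x_0(t))$ are symmetries of the form $\zeta+i\alpha_j+o(1)$, with $\alpha_j$ real and bounded.

\medskip\noindent{\bf Step 2. The failure of periodicity.}
We claim that there are an integer $m\ge1$ and a set $E'\subset E$ of positive measure such that, for $t\in E'$, no relation
\begin{equation}\label{defect}
\varphi_1(\zeta+2\pi im)-\varphi_1(\zeta)-2\pi im=\varepsilon e^{\kappa\zeta}(1+o(1))
\end{equation}
holds with a constant $\kappa$, with $\varepsilon\to0$ and with $\log|\varepsilon|=O(T)$. We treat two cases.

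\medskip{\bf Case A.} $\nabla u_*=\nabla U$ on a set $E'\subset E$ of positive measure.

Take $m=1$. For $2\le i<j$, the function $(x_j-x_i)/x_i$ is a nonzero constant times $1+o(1)$. Among many of the numbers $e^{i\alpha_j}$, two are close. A diagonal argument therefore gives a symmetry $\varphi_j\circ\varphi_i^{-1}=\zeta+\beta(1+o(1))$ with $0\ne\beta\to0$. If \eqref{defect} holds, then $\varphi_1^{-1}\circ\tau^{-1}\circ\varphi_1\circ\tau=\zeta+\varepsilon e^{\kappa\zeta}(1+o(1))$. Lemma \ref{parallel} forces $\kappa=0$, which is impossible by Lemma \ref{comm}.

\medskip{\bf Case B.} $\nabla u_*\ne\nabla U$ almost everywhere on $E$.

Then $d=U(t)-u_*(t)>0$. For $j\ge3$, and suitable branches of the logarithms,
$$\omega_j:=\varphi_j\circ\varphi_2^{-1}=\zeta+\varepsilon_je^{-\beta\zeta}(1+o(1)),\qquad|\varepsilon_j|=e^{-(d+o(1))T},$$
with a constant $\beta=\beta(t)\ne0$. Put $\omega_2=\mathrm{id}$. Fix a large $k$ and apply Lemma \ref{fatou} to $\omega_3$, with $L=1/|\varepsilon_3|$. We get $\xi\circ\omega_j=\xi+s_j+O(L^{-k})$, where $s_2=0$. Since all differences $x_i-x_j$ have the same limit $u_*$, we have $|s_i-s_j|=L^{o(1)}$ for $i\ne j$. Normalize $\xi$ so that $\eta=\beta\varepsilon_3\xi\to e^{\beta\zeta}$, and write $\partial=d/d\eta$. Taylor's formula gives
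\begin{equation}\label{taylor}
e^{\omega_j}=\sum_{i<k}\frac{(\beta\varepsilon_3s_j)^i}{i!}\,\partial^ie^\zeta+O(L^{-k+o(1)}).
\end{equation}
Recall that $x_j=x_0(t)\,e^{\omega_j}\circ\varphi_2$. Hence $x_2,\dots,x_{2k+1}$ are within $e^{-kdT/2}$ of a space of dimension $k$. By \eqref{rank} their $\delta$ is eventually at least $ck^2$, with $c>0$ independent of $k$. This contradicts \eqref{upper2}, so we are in case (II).

Thus $\sum_{j=2}^{m_1+2}c_jx_j=0$ with $\max|c_j|=1$. By the Vandermonde determinant, $|\sum_jc_js_j^i|=L^{o(1)}$ for some $i\le m_1$. Put $k'=k-m_1-1$. From \eqref{taylor} we obtain a polynomial $P$ of degree less than $k$, whose largest coefficient has modulus $1$, such that $P(\partial)e^\zeta=O(L^{-k'})$. Along a subsequence, $P$ equals $P_1P_2$ up to a factor $\asymp1$, where $P_1$ is monic with convergent roots and $P_2\to1$.

Put $Y=P_2(\partial)e^\zeta$, so that $Y\to e^\zeta$. Variation of constants for $P_1(\partial)Y=O(L^{-k'})$ gives
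\begin{equation}\label{entire}
Y=\Phi(\eta)+O(L^{-k'}),
\end{equation}
where $\Phi$ is entire and locally bounded uniformly in $n$. In the limit, $e^\zeta$ is an entire function of $e^{\beta\zeta}$. So $\beta=1/m$ with an integer $m\ge1$. We choose $E'$ so that $m$ is constant on it.

By Lemma \ref{fatou}(c), $\eta\circ\tau^m=\mu\eta+b+O(L^{-k})$, and $\rho:=|\mu-1|+|b|\to0$. Let $\tau_*=\tau^m+o(1)$ be the map with $\eta\circ\tau_*=\eta$. Composition with $\tau_*$ commutes with $\partial$, so \eqref{entire} gives
$$P_2(\partial)\big(e^{\tau_*}-e^\zeta\big)=O(L^{-k'}).$$
If $\rho L^{k'}\to\infty$ along a subsequence, then $(e^{\tau_*}-e^\zeta)/\rho$ has a nonzero limit along a further subsequence. This is impossible because $P_2\to1$. Hence $\eta\circ\tau^m=\eta+O(L^{-k'})$.

By Lemma \ref{fatou}(c) again, $\varphi_1$ is affine in $\eta$ up to $O(L^{-k})$. So $\eta\circ\varphi_1\circ\tau^m$ and $\eta\circ\tau^m\circ\varphi_1$ differ by $O(L^{-k'})$. The maps $\varphi_1\circ\tau^m$ and $\tau^m\circ\varphi_1$ have the same limit, so they also differ by $O(L^{-k'})$. As $k'$ is arbitrary, \eqref{defect} is impossible. This proves the claim.

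\medskip\noindent{\bf Step 3. The contradiction.}
Put $\lambda=x_1/x_0$ and $A_k(z)=\prod_{|p|\le k}(z-p/m)$. For $1\le b\le k$ let
$$F_{k,b}=A_k\Big(\frac d{d\zeta}\Big)\lambda^b,\qquad\text{where}\quad\frac d{d\zeta}=\frac{x_0}{x_0'}\frac d{dt}.$$
Then $Q_{k,b}=x_0^k(x_0')^{4k+2}F_{k,b}$ is a differential polynomial in $x_0,x_1$. We may assume that all $T^{-1}\log|Q_{k,b}|$ converge. Let $h_k\le0$ be the maximum over $b$ of the limits, and put $v_k=h_k-(5k+2)U$. Almost everywhere on $E'$, the value $v_k(t)$ is the limit of $T^{-1}\log\max_b|F_{k,b}(t)|$. In particular $v_k\le0$ there. We claim that, if $h_k\not\equiv-\infty$,
\begin{equation}\label{grad}
|\nabla v_k|\ge\frac km|\nabla U|\qquad\text{almost everywhere on }E'.
\end{equation}

Indeed, by Lemma \ref{locexp}, for almost every $t\in E'$ some $F=F_{k,b}$ satisfies $F(\zeta)=F(0)e^{\kappa\zeta}(1+o(1))$, where $|\kappa|=|\nabla v_k|/|\nabla U|$ and $\log|F(0)|=O(T)$. Also $F(0)\to0$, since $A_k(0)=0$. Variation of constants gives
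\begin{equation}\label{voc}
\lambda^b=\sum_{|p|\le k}\Big(c_pe^{p\zeta/m}+\frac1{A_k'(p/m)}\int_0^\zeta e^{p(\zeta-z)/m}F(z)\,dz\Big).
\end{equation}
Using the partial fraction expansion of $1/A_k$, we obtain
$$\lambda^b(\zeta+2\pi im)-\lambda^b(\zeta)=F(0)e^{\kappa\zeta}\Big(\frac{e^{2\pi im\kappa}-1}{A_k(\kappa)}+o(1)\Big).$$
The fraction is an entire function of $\kappa$ without zeros in $|\kappa|\le k/m$. So $|\kappa|\le k/m$ would give a relation \eqref{defect}. This proves \eqref{grad}.

Now let $k=\nu^2/8$, with $\nu=4^i\to\infty$. Along a subsequence, $h_k/k$ tends to $-\infty$ or to a subharmonic function $h$. In the second case $v=h-5U$ satisfies $v\le0$ and, by \eqref{grad}, $\nabla v\ne0$ almost everywhere on $E'$. Hence $v<0$ almost everywhere on $E'$. In both cases there is $c>0$ such that, for infinitely many $\nu$, we have $v_k<-ck$ on a subset of $E'$ of measure at least $|E'|/2$.

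At the points of this subset, \eqref{voc} shows that each $x_0^ax_1^b=x_0^{a+b}\lambda^b$ in $\mathcal P_i$ is within $e^{-ckT}$ of the span of the functions $e^{p\zeta/m}$, $-k\le p\le k+2m\nu$. For large $\nu$ this span has dimension at most $\nu^2/2$. By \eqref{rank},
$$\liminf_{n\to\infty}\delta(\mathcal P_i)\ge c|E'|\nu^4/32 .$$
This contradicts \eqref{upper}, and Theorem \ref{dep} is proved.

\section{Proof of Theorem \ref{division}}

\subsection{Some Lemmas}

For a nonconstant entire function $G$, let $C_G$ be the analytic curve $\{(x,y):G(x)=G(y)\}$. The first lemma is a special case of a theorem of Grauert; see \cite{ER,Ng}.

\begin{lemma}\label{quot}
Let $R$ be a union of irreducible components of $C_G$ containing the diagonal. Suppose that the conformal germs whose graphs lie in $R$ are closed under inversion and composition. Then $R=\{q(x)=q(y)\}$ for a holomorphic map $q$ of $\C$ onto $S$, where $S=\C$ or $S=\C^*$.
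\end{lemma}

\begin{proof}
The set $R$ is closed and its projections are open. So it is an equivalence relation, and the quotient $S$ is Hausdorff. In a local coordinate $\xi$ in which $G-\xi^m$ is constant, $R$ is the orbit relation of a rotation group of some order $e$. The functions $\xi^e$ are charts for $S$. This surface is noncompact because $G$ descends to it, and it is not hyperbolic because $q$ is nonconstant.
\end{proof}

By a \emph{branch} of $G$ we mean a series
\begin{equation}\label{branch}
\varphi(\zeta)=\zeta+i\alpha+\sum_{r>0}a_re^{-r\zeta},\qquad\alpha\in\mathbb R,
\end{equation}
which converges in a right half-plane and preserves $G(e^\zeta)$. Here the $r$ are rational numbers with a common denominator. The branches form a group containing $\tau$. We call $\varphi$ \emph{parabolic} if $\alpha=0$ and $\varphi\ne\mathrm{id}$. Its \emph{leading term} is then the first nonzero term of the sum.

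\begin{lemma}\label{alg}
Let $G$ be a nonconstant entire function.
\begin{enumerate}
\item[(a)] The leading terms of two parabolic branches have the same exponent $r$ and a real ratio. If a parabolic branch exists, then $r\alpha\in\pi\Z$ for every branch.
\item[(b)] Let $x_0,\dots,x_k$ be nonconstant, pairwise algebraically dependent germs with $G\circ x_0=\dots=G\circ x_k$. Let $Y$ be the normalization of the affine algebraic curve on which they lie. At each puncture of $Y$, all $x_j$ have a pole of the same order $e$, and $\log x_j$ is a branch as a function of $\log x_0$. Moreover $e\le2$, and $e=1$ if $G$ has no parabolic branch.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{parallel}, applied near $\zeta=n\to+\infty$. Conjugation by \eqref{branch} multiplies a leading term by $e^{-ir\alpha}$, which gives the second. In particular, conjugation by $\tau$ shows that $2r\in\Z$.

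At a puncture some $x_j$ has a pole. Then $G\circ x_j$ is unbounded, so all $x_j$ have poles. Comparing the maxima of $|G|$ on small loops around the puncture, we get $|x_j/x_0|\to1$. Hence $\log x_j=\varphi(\log x_0)$ with a branch $\varphi$. If $\varphi$ had an exponent outside $\frac12\Z$, the first such exponent would be the leading exponent of the commutator of $\varphi$ and $\tau^2$, contrary to $2r\in\Z$. So all $x_j$ are Laurent series in $x_0^{-1/2}$. Since they generate the function field of $Y$, we get $e\le2$. If there is no parabolic branch, then $\varphi$ commutes with $\tau$, and $e=1$.
\end{proof}

\begin{lemma}\label{sheets}
Let $f$ be transcendental entire and $v=f^K$. There is an integer $L=L(f,K)$ with the following property. Let $u$ be an entire function which commutes with $f$, with $M(r,u)\ge M(r,f^L)$ for large $r$. Let $Z_0,\dots,Z_N$ be germs of $v^{-1}$ at a point $w_0$ such that the $x_j=u\circ Z_j$ are distinct, with $N$ as in Theorem \ref{dep}. Then $x_0$ and $x_1$ are algebraically dependent.
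\end{lemma}

\begin{proof}
Note that $v\circ x_j=u$ for all $j$. We treat two cases.

\medskip{\bf Case A.} Some iterate of $f$ has positive lower order.

Then $e^r\le M^k(r,f)$ for a fixed $k$ and all large $r$. Let $\Sigma$ be the Riemann surface obtained by continuing $Z_0,\dots,Z_N$ simultaneously. Suppose that $x_0,x_1$ are algebraically independent. By Theorem \ref{dep}, $\Sigma$ is hyperbolic and the lift of $x_0$ to $\D$ has finite order. So
\begin{equation}\label{schottky}
\log^+\log^+|x_0|\le C(1+\operatorname{dist}),
\end{equation}
where dist is the hyperbolic distance in $\Sigma$ from the initial point.

Let the $Z_j$ be holomorphic in $D(w_0,2r_0)$, let $R$ be large, and put $\rho=R^A$. For a fixed sign consider the disjoint spirals
$$\gamma_y(r)=w_0+re^{i(y\pm\log r)},\qquad r_0\le r\le2e^{2\pi}R,\quad0\le y<2\pi .$$
Continue $Z_j$ along each of them as far as possible subject to $|Z_j|<\rho$. Apart from finitely many $y$, the continuation can stop early only by reaching $|Z_j|=\rho$. The map $Z_j$ is injective on the region swept out.

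In the metric $|dz|/(1+|z|)$, the disk $D(0,\rho)$ has area $O(\log\rho)$, and a lift which reaches its boundary has length at least $\frac12\log\rho$. By the Cauchy--Schwarz inequality, the set of $y$ for which this happens has measure $O(\log R/\log\rho)$. Fix $A$ so large that all $Z_j$ continue along the whole of $\gamma_y$ for a set of $y$ of measure at least $\pi$. As $D(0,\rho)$ has Euclidean area $\pi\rho^2$, one of these $y$ satisfies
$$\sum_j\int_{\gamma_y}|Z_j'|^2\,|dw|\le C\rho^2 .$$

If $|z|\le\rho$ and $v'(z)\ne0$, the inverse germ of $v$ at $v(z)$ extends to a disk of radius $c|v'(z)|^2/M(2\rho,v)$. So the hyperbolic density of $\Sigma$ along $\gamma_y$ is at most $CM(2\rho,v)\sum_j|Z_j'|^2$, and the lift of $\gamma_y$ has hyperbolic length at most $C\rho^2M(2\rho,v)$.

Choose one such spiral for each sign. Their union contains a Jordan curve around $D(0,R)$, and hence a point at which $|v\circ x_0|=|u|\ge M(R,u)$. By \eqref{schottky}, for large $R$,
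$$M(R,u)\le M\big(\exp\exp M(R^{A+1},v),\,v\big).$$
By \eqref{polya}, the right side is eventually less than $M(R,f^L)$, with $L$ depending only on $f$ and $K$. This is a contradiction.

\medskip{\bf Case B.} All iterates of $f$ have lower order zero.

By Baker \cite[Theorem 7]{Ba58}, a function commuting with $f$ satisfies $M(r,u)<M(r,f^p)$ for some $p$ and large $r$. So $E=u\circ v=v\circ u$ has lower order zero. By Kjellberg's theorem \cite{Kj} its minimum modulus is unbounded. Hence the component $\Omega_R$ of $E^{-1}(D(0,R))$ containing $0$ is bounded.

For generic large $R$, the sets $\Omega_R$, $u(\Omega_R)$, $v(\Omega_R)$ are Jordan domains, and they exhaust $\C$ as $R\to\infty$. Together with $D(0,R)$ they form a commutative square of proper maps. Attach a disk to each domain, extend the maps by power maps, and uniformize. We obtain polynomials with $a\circ b=c\circ d$, where $b$, $d$, $c$ model $v|_{\Omega_R}$, $u|_{\Omega_R}$, $v|_{u(\Omega_R)}$.

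By the theorems of Engstrom and Ritt \cite{Ritt22,ZM}, we can write $b=b_1\circ w$ and $d=d_1\circ w$ with $\deg b_1$ and $\deg d_1$ coprime. Moreover $a_1\circ b_1=c_1\circ d_1$ for right factors $a_1$ of $a$ and $c_1$ of $c$, where $\deg c_1=\deg b_1$. Of $b_1$ and $d_1$, one of smallest degree is a power or a Chebyshev polynomial up to affine maps, so it has at most two critical values.

Apply Lemma \ref{quot} to the common components of $C_u$ and $C_v$. We get $v=B\circ q$ and $u=D\circ q$. On $\Omega_R$ the map $q$ has the same fibers as $w$. So the domains $q(\Omega_R)$ are simply connected, $S=\C$, and $B,D$ are modelled on $q(\Omega_R)$ by $b_1,d_1$. Letting $R\to\infty$, we see that one of $B,D$ has at most two critical values. Neither function is bounded on a curve tending to infinity, so neither has a finite asymptotic value. A transcendental entire function with finitely many singular values is bounded on such a curve. Hence $B$ or $D$ is a polynomial.

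If $D$ is a polynomial, then $M(r,u)\le M(2r,v)^C$, which is excluded for large $L$. So $B$ is a polynomial, say of degree $n$. Let $Y$ be the component of $C_v$ containing $(x_0,x_1)$. On any compact connected part of $Y$ we have $c_1(x)=c_1(y)$ once $R$ is large, and $\deg c_1=n$. So the equivalence relation generated by $Y$ has classes of at most $n$ points. Its quotient map $Q$ from Lemma \ref{quot} is therefore a polynomial, and $Q(x_0)=Q(x_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{division}}

It suffices to show that, for large $L$, the function $u$ is constant on the fibers of $f$. Indeed, this statement for $f^2$ gives $u=u_2\circ f^2$ with $u_2$ holomorphic on $f^2(\C)$. Then $u_1=u_2\circ f$ is holomorphic wherever $f(z)\in f^2(\C)$, and this is the whole plane. For if $f^2$ omits a value $w$ taken by $f$, then $f^{-1}(w)$ is a value omitted by $f$, so $f^2$ would omit two values.

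We fix a large $K$, depending only on $f$, and take $L$ so that Lemma \ref{sheets} applies to $f^i$ for $K-3\le i\le K$. Suppose that $u$ is not constant on the fibers of $f$.

\medskip\noindent{\bf Step 1. Three algebraic curves.}
By the Gross star theorem \cite{Ne}, an inverse germ of an entire function continues along almost every ray. So a finite tuple of germs of $(f^i)^{-1}$ at a common point can be continued along a path arbitrarily close to any given path. Hence the first member of the tuple maps the Riemann surface of the tuple onto a dense open set. There are only countably many such surfaces. By Baire's theorem, there is a point $w_0$ which, with all its iterated preimages, lies in all these open sets, and none of these points is a critical or omitted value of $f$. We then have:
\begin{itemize}
\item[$(*)$] Every finite tuple of germs of $(f^i)^{-1}$ can be continued so that its first member becomes any prescribed germ of $(f^i)^{-1}$ at $w_0$, or at an iterated preimage of $w_0$.
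\end{itemize}

Let $\mathcal S_i$ be the set of germs $u\circ Z$, where $Z$ is a germ of $(f^i)^{-1}$ at $w_0$. Composition with $f$ maps $\mathcal S_{i+1}$ onto $\mathcal S_i$. By our assumption and $(*)$, every element has at least two preimages. So $\#\mathcal S_i\ge2^i$. We take $2^{K-3}>N$. By Lemma \ref{sheets}, any two members of $\mathcal S_i$ are algebraically dependent for $K-3\le i\le K$.

Let $K-3\le i\le K-1$. A finite subset of $\mathcal S_i$ defines a curve $Y$ as in Lemma \ref{alg}. A set of its preimages in $\mathcal S_{i+1}$ defines a curve $Y'$, and $f$ induces a holomorphic map $Y'\to Y$. This map is not algebraic, as $f$ is transcendental. By Picard's theorem, $Y$ is $\C$ or $\C^*$. By Lemma \ref{alg}(b), the coordinate functions have degree at most $4$ on $Y$.

It follows that the field generated by all of $\mathcal S_i$ is finitely generated. So there is one curve $Y_i\in\{\C,\C^*\}$ on which all members of $\mathcal S_i$ are regular functions, with the same poles. Fix $x_{K-1}\in\mathcal S_{K-1}$ and put $x_{K-2}=f\circ x_{K-1}$ and $x_{K-3}=f\circ x_{K-2}$. There are holomorphic maps $F_i:Y_{i+1}\to Y_i$ with
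\begin{equation}\label{semi}
f\circ x_{i+1}=x_i\circ F_i,\qquad i=K-3,\,K-2 .
\end{equation}

Choose a finite tuple of germs of $(f^{K-1})^{-1}$, beginning with one which defines $x_{K-1}$, that yields generators of all three fields. By $(*)$ we can continue it so that $x_{K-1}$ becomes any prescribed member of $\mathcal S_{K-1}$. The continuation embeds each field into itself. The embedding is onto, since all members of $\mathcal S_i$ have the same degree. We obtain automorphisms $\gamma_i$ of $Y_i$ with
\begin{equation}\label{equiv}
F_i\circ\gamma_{i+1}=\gamma_i\circ F_i,\qquad f^i\circ x_i\circ\gamma_i=f^i\circ x_i .
\end{equation}
The triples $(\gamma_{K-3},\gamma_{K-2},\gamma_{K-1})$ satisfying \eqref{equiv} form a group, whose image in $\operatorname{Aut}Y_{K-3}$ has at least $2^{K-3}$ elements. So we can choose a triple in which $\gamma_{K-3}$ has order at least $2^{K-4}$, possibly infinite. By \eqref{equiv}, the orders do not decrease with $i$. An automorphism of $\C$ or $\C^*$ of order greater than two which preserves a nonconstant holomorphic function is a translation of $\C$ or a rotation of finite order.

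\medskip\noindent{\bf Step 2. Translations.}
Suppose that $\gamma_{K-2}$ has infinite order. We may take $Y_{K-1}=Y_{K-2}=\C$, with both automorphisms equal to $t\mapsto t+1$. Then $F_{K-2}(t)-t$ has period $1$, and $x=x_{K-1}$ and $\tilde x=x_{K-2}$ are polynomials.

The maps $x(t)\mapsto x(t+1)$ and $\tilde x(t)\mapsto\tilde x(t+1)$ give parabolic branches of $f^{K-1}$. By Lemma \ref{alg}(a), $x$ and $\tilde x$ have the same degree, and $\tilde x(t)=x(\rho t+O(1))$ as $t\to\infty$, for a real $\rho\ne0$. Consider the sequences $x(t_n)$ with $t_n\to\infty$ and $\im t_n$ bounded. By \eqref{semi}, $f$ maps such a sequence to a sequence of the same kind. So $f^{K-1}(x(t_n))\to\infty$. This is impossible, because $f^{K-1}\circ x$ has period $1$.

\medskip\noindent{\bf Step 3. Rotations.}
Thus $\gamma_{K-2}$ and $\gamma_{K-3}$ are rotations of finite order at least $2^{K-4}$. Suppose that some iterate of $f$ has a parabolic branch. All later iterates have it too, and Lemma \ref{alg} bounds the order of $\gamma_{K-3}$ in terms of its leading exponent. For large $K$ this is impossible.

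So no iterate of $f$ has a parabolic branch, and $x_{K-2}$ and $x_{K-3}$ have simple poles. We show that, for a suitable parameter $t$ in which $\gamma_i$ is linear, each of them is one of two functions determined by $f$.

If $Y_i=\C$, then $x_i=t+z_0$, where $z_0$ is the center of a rotation preserving an iterate of $f$. There is at most one such center, since two would give a translation, which is a parabolic branch.

If $Y_i=\C^*$, then $x_i=A(t+1/t)+B$, which is determined by its two critical values. By \eqref{semi}, all but finitely many preimages under $f$ of each of these values are multiple. By Nevanlinna's second main theorem, $f$ has at most two finite values with this property.

By \eqref{semi}, the map $F=F_{K-3}$ therefore belongs to a finite set which depends only on $f$. It is not rational, so $tF'(t)/F(t)$ is nonconstant. By \eqref{equiv} this function is invariant under $\gamma_{K-2}$. So the order of $\gamma_{K-2}$ is bounded in terms of $f$. For large $K$ this is a contradiction, and Theorem \ref{division} is proved.

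\section{Proofs of Theorems \ref{cascade} and \ref{main}}

\subsection{Some Lemmas}

\begin{lemma}\label{julia}
Let $f,g$ be permutable transcendental entire functions. If $f^k=p\circ g$ with $p$ entire, then $F(f)\subset F(g)$.
\end{lemma}

\begin{proof}
The function $p$ commutes with $f$, so it maps repelling periodic points of $f$ to such points. Hence $p(J(f))\subset J(f)$. Thus $g(z)\in J(f)$ implies $z\in J(f)$. So $g(F(f))\subset F(f)$, and Montel's theorem applies.
\end{proof}

Call a disk $B$ \emph{active} for a transcendental entire function $u$ if $B$ meets both $J(u)$ and $u(B)$, and $u$ is not injective on $B$.

\begin{lemma}\label{active}
There is an absolute constant $\Lambda$ such that, if $D(z,r)$ is active for $u$ and $R\ge\Lambda r$, then:
\begin{enumerate}
\item[(a)] $u[D(z,R)]\supset D(z,2R)$;
\item[(b)] there is $R'\ge R$ with $u(D(z,R))\subset D(z,R')$ and $u[D(z,\lambda R)]\supset D(z,2\lambda R')$ for all $\lambda\ge\Lambda$.
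\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho\ge r$ and $\lambda\ge2$. On $D(z,\rho)$ we have $|u'-u'(z)|\le C\osc(\lambda\rho)/(\lambda^2\rho)$. As $u$ is not injective there, $|u'(z)|$ satisfies the same bound. Hence
$$\osc(\lambda\rho)\ge c\lambda^2\osc(\rho).$$
Also $\osc(3r)\ge r$, since otherwise $u$ would map $D(z,3r)$ into itself, although this disk meets $J(u)$. So $|u(z)-z|\le r+\osc(r)\le2\osc(3r)$. By \eqref{koebe}, if $\Lambda$ is large and $R\ge\Lambda r$, then $u[D(z,R)]\supset D(z,\osc(R/2)/16)$. Both assertions follow, with $R'=3\osc(R)$.
\end{proof}

Let $f,g$ be permutable transcendental entire functions. For $e=(m,n)$ with $m,n\ge0$, put $\Phi_e=f^m\circ g^n$. For general $e\in\Z^2$ we say that $\Phi_e$ \emph{exists} if there is an entire function $\Phi_e$ with $\Phi_e\circ\Phi_{e'}=\Phi_{e+e'}$ whenever $e'$ and $e+e'$ have nonnegative entries. Nonconstant right factors can be cancelled. So one such $e'$ suffices, $\Phi_e$ is unique and commutes with $f$ and $g$, and $\Phi_e\circ\Phi_{e'}=\Phi_{e+e'}$ whenever the left side exists.

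\begin{lemma}\label{time}
There are $\theta>0$ and $C_0>0$ such that, with $\ell(m,n)=m+n\theta$, the function $\Phi_e$ exists and is transcendental whenever $\ell(e)\ge C_0$.
\end{lemma}

\begin{proof}
Take a disk $D=D(0,r_0)$ so large that $f[D]$ and $g[D]$ contain $100D$. For $e$ with nonnegative entries put $V_e=\Phi_e[D]$ and $\rho_e=M(r_0,\Phi_e)$. An inclusion $V_e\subset V_{e'}$ implies $V_{e+d}\subset V_{e'+d}$, and hence $V_{ke}\subset V_{ke'}$. By \eqref{koebe} and Schwarz's lemma,
\begin{equation}\label{round}
V_e\subset D(0,\rho_e)\subset V_{e+(1,0)} .
\end{equation}

Let $a_n$ be the least $m$ with $\rho_{0,n}\le\rho_{m,0}$. Then $V_{0,n}\subset V_{a_n+1,0}$ and $V_{a_n-1,0}\subset V_{1,n}$. So for all $k,n\ge1$,
$$V_{k(a_n-1),0}\subset V_{k,kn}\subset V_{k+n(a_k+1),0},$$
which gives $(a_n-2)/n\le(a_k+1)/k$. Hence $|a_n-n\theta|\le2$ for some $\theta$, and $\theta>0$ because $a_n\to\infty$. Thus every $V_e$ with first entry large lies between two domains $V_{j,0}$ with $j=\ell(e)+O(1)$.

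If $\Phi_e$ exists, then $\Phi_e[V_{e'}]=V_{e+e'}$. By \eqref{round}, every large disk about $0$ lies between $V_{j,0}$ and $V_{j+2,0}$ for some $j$. So there is an absolute constant $C$ such that, for $\ell(e)\ge C+1$ and large $r$,
\begin{equation}\label{growth}
M(r,f^{\lfloor\ell(e)\rfloor-C})\le M(r,\Phi_e)\le M(r,f^{\lfloor\ell(e)\rfloor+C}).
\end{equation}

The upper bound applies in particular to the iterates of $g$. Hence there is $C_0$ such that, if $\Phi_e$ exists and $\ell(e)\ge C_0$, then Theorem \ref{division} applies to $u=\Phi_e$ both for $f$ and for $g$. This means that $\Phi_{e-(1,0)}$ and $\Phi_{e-(0,1)}$ exist. Every $e$ with $\ell(e)\ge C_0$ is reached by such steps from a point with nonnegative entries. Transcendence follows from \eqref{growth}.
\end{proof}

\subsection{Proof of Theorem \ref{cascade}}

Suppose that such a family exists, and put $h_0=\mathrm{id}$. By Lemma \ref{julia}, all $h_s$ with $s>0$ have the same Julia set $J$. Let $s_0>s_1>\dots$ be the numbers produced by the Euclidean algorithm, starting from $\{s_0,s_1\}=\{1,\theta\}$. They are positive, and $\sum s_n<\infty$. Choose a large disk $B_1$ which is active for $h_{s_1}$ and meets $h_{s_0}(B_1)$, and put $D=\Lambda B_1$.

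We claim that there are disks $B_n$ and a \emph{bounded} sequence of times $\tau_n$ such that
\begin{equation}\label{state}
B_n\text{ is active for }h_{s_n},\qquad B_n\cap h_{s_{n-1}}(B_n)\ne\emptyset,\qquad\Lambda B_n\subset h_{\tau_n}[D].
\end{equation}
This holds for $n=1$ with $\tau_1=0$. Suppose it holds for $n$. Write $a,b,c$ for $s_{n-1},s_n,s_{n+1}$, so that $a=kb+c$ with an integer $k\ge1$. Put $V=\Lambda B_n$ and $K=h_{kb}[V]$.

By Lemma \ref{active}(a), $K\supset V$. So $K$ meets $J$ and $h_b(K)$. It also meets $h_c(K)$, which contains $h_a(B_n)$. The same three properties hold for each image $h_{jc}(K)$. If $jc>b$, then $h_{jc}$ has the right factor $h_b$ and is not injective on $K$. Hence, for some $j\ge0$ with $jc\le b$, the map $h_c$ is not injective on $K'=h_{jc}(K)$. Let $B_{n+1}$ be a disk with center in $K'$ and radius $\operatorname{diam}K'$. It has the first two properties in \eqref{state}.

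Put $\sigma=kb+jc\le2a$, so that $K'\subset h_\sigma[V]$. By \eqref{koebe} and Schwarz's lemma, $\Lambda B_{n+1}\subset h_\sigma[2^pV]$ for an absolute constant $p$. By Lemma \ref{active}(a), $2^pV\subset h_{pb}[V]$. So we can take
$$\tau_{n+1}=\tau_n+\sigma+pb\le\tau_n+(p+2)s_{n-1}.$$
This proves the claim.

Let $z$ be the center of $B_n$ and $R=\operatorname{diam}h_{\tau_n}(D)$. By \eqref{koebe} there is a disk $D'\supset D$, independent of $n$, with
$$h_{\tau_n}(D)\subset D(z,R),\qquad h_{\tau_n}[D']\supset D(z,\Lambda R).$$
Apply Lemma \ref{active}(b) to $h_{s_n}$ a total of $k=\lfloor1/s_n\rfloor$ times. With $\sigma=\tau_n+ks_n$, we obtain $R''$ such that
$$h_\sigma(D)\subset D(z,R''),\qquad h_\sigma[D']\supset D(z,2^kR'').$$
So the hyperbolic diameter of $h_\sigma(D)$ in $h_\sigma[D']$ tends to $0$ as $n\to\infty$. Fix an integer $S>1+\sup\tau_n$. By the Schwarz--Pick lemma for $h_{S-\sigma}$, the set $h_S(D)$ has hyperbolic diameter $0$ in $h_S[D']$. Then $h_S$ is constant, which is a contradiction.

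\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Let $\theta$, $\ell$, $C_0$ be as in Lemma \ref{time}, and put $\mathcal K=\{e\in\Z^2:\ell(e)\ge C_0\}$. Apply Lemma \ref{quot} to the components common to all the curves $C_{\Phi_e}$, $e\in\mathcal K$. We obtain $q:\C\to S$ and holomorphic functions $p_e$ on $S$ with $\Phi_e=p_e\circ q$. If $S=\C^*$ and all $p_e$ extend holomorphically to one of the punctures, we add this puncture to $S$. By construction, two nonconstant holomorphic maps into $S$ coincide if their compositions with every $p_e$ do.

We claim that for each $d\in\Z^2$ with $\ell(d)\ge0$ there is a holomorphic map $h_d:S\to S$ with
\begin{equation}\label{hd}
p_e\circ h_d=p_{e+d}\qquad(e\in\mathcal K).
\end{equation}
Fix $e_0\in\mathcal K$ and define $h_d$ by $h_d\circ q\circ\Phi_{e_0}=q\circ\Phi_{e_0+d}$. This is consistent: along any curve of pairs of points identified by $q\circ\Phi_{e_0}$, the functions
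$$p_e\circ q\circ\Phi_{e_0+d}=p_{e+d}\circ q\circ\Phi_{e_0}$$
take equal values at the two points, for every $e\in\mathcal K$. So $h_d$ is holomorphic and satisfies \eqref{hd} on $S$ minus at most one point. Near that point all $p_e\circ h_d$ are bounded. Hence $h_d$ neither has an essential singularity there nor tends to a puncture. This proves the claim.

By \eqref{hd} we have $h_d\circ h_{d'}=h_{d+d'}$, and $h_e=q\circ p_e$ for $e\in\mathcal K$. If $\ell(d)>0$, some iterate of $h_d$ has the form $q\circ\Phi_e\circ p_e$. So $h_d$ is transcendental and null-homotopic.

\medskip{\bf Case A.} $\theta$ is irrational.

If $S=\C$, the maps $h_d$ with $\ell(d)>0$ contradict Theorem \ref{cascade}. If $S=\C^*$, their lifts under $\exp$ have period $2\pi i$. Fix a lift $H$ of $h_{(1,0)}$. Each $h_d$ then has exactly one lift which commutes with $H$. These lifts satisfy the semigroup law and again contradict Theorem \ref{cascade}.

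\medskip{\bf Case B.} $\theta=m/n$ with integers $m,n\ge1$.

Put $d=(m,-n)$. Then $A=h_d$ is an automorphism of $S$, with inverse $h_{-d}$. Fix $e\in\mathcal K$ and write $p=p_e$. If $A$ has finite order $k$, then $\Phi_{e+kd}=\Phi_e$ by \eqref{hd}. So $f^{km}=g^{kn}$, and we are done.

Suppose that $A$ has infinite order. It commutes with the transcendental map $q\circ p$. By comparing Laurent coefficients, we see that such a map cannot commute with $z\mapsto\lambda z$ unless $\lambda$ is a root of unity. So $S=\C$, and we may take $A(z)=z+1$. Then
\begin{equation}\label{qp}
q(p(z+1))=q(p(z))+1 .
\end{equation}

The entire functions $p(z+j)$, $j\in\Z$, are distinct, and have the same composition with $G=e^{2\pi iq}$. By Theorem \ref{dep} they are pairwise algebraically dependent. The curves defined by finitely many of them receive a nonconstant map from $\C$, so they are $\C$ or $\C^*$. By Lemma \ref{alg}(b) the coordinate functions have degree at most $4$. As in Section 3, all these functions therefore lie on a single curve $Y\in\{\C,\C^*\}$. Write $p=x\circ t$, where $t:\C\to Y$ and $x$ is a regular function on $Y$.

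The shift $z\mapsto z+1$ induces an automorphism $\gamma$ of $Y$. By \eqref{qp}, the function $\Psi=q\circ x$ satisfies $\Psi\circ\gamma=\Psi+1$. On $\C^*$ this is impossible, since automorphisms preserve the constant Laurent coefficient. So $Y=\C$, and $\gamma$ is a translation because it has no fixed point. By Lemma \ref{alg}(b), $x$ is a polynomial of degree at most two. If it were quadratic, we would have $x(\gamma(t_0))=x(t_0)$ for some $t_0$, contrary to $\Psi\circ\gamma=\Psi+1$. Hence $x$ is affine, and $p(z+1)=p(z)+c$ for some $c\ne0$.

By \eqref{hd}, $\Phi_{e+d}=\Phi_e+c$. Composing with $g^n$ on the right gives $f^m\circ\Phi_e=g^n\circ\Phi_e+c$, so $f^m=g^n+c$. Finally, $f$ and $g$ commute with both $\Phi_e$ and $\Phi_e+c$, so they commute with $z\mapsto z+c$. This proves Theorem \ref{main}.

\medskip
If $c\ne0$, then $f'$ has period $c$, which gives the first assertion of Corollary \ref{cor}. By Lemma \ref{time}, each of $f,g$ is a right factor of an iterate of the other, so $J(f)=J(g)$ by Lemma \ref{julia}. The last assertion holds because adding a constant does not change the singular directions of a function.

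\section{Remarks}

Theorem \ref{main} describes all permutable pairs up to passing to iterates. Indeed, whenever $f$ commutes with $z\mapsto z+c$, it commutes with every $f^m+kc$, $k\in\Z$. As with the theorem for rational functions, it does not describe the pairs of roots of a given common iterate. Our proof gives no bound for $m$ and $n$.

A growth condition is needed in Theorem \ref{dep}. On a small disk, arbitrarily many branches of $G^{-1}$ satisfy its equation, and for $G(z)=z+e^z$ no two of them are algebraically dependent. The constant $N$ comes from a compactness argument and Ramsey's theorem, and we do not know its least value.

The maximum principle enters through Lemma \ref{lattice}, which fails for elliptic functions. So the method does not apply directly to meromorphic functions with poles.

\begin{thebibliography}{99}

\bibitem{Ba58} I. N. Baker, \emph{Zusammensetzungen ganzer Funktionen}, Math. Z. \textbf{69} (1958), 121--163.

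\bibitem{Ba62} I. N. Baker, \emph{Permutable entire functions}, Math. Z. \textbf{79} (1962), 243--249.

\bibitem{Ba84} I. N. Baker, \emph{Wandering domains in the iteration of entire functions}, Proc. London Math. Soc. (3) \textbf{49} (1984), 563--576.

\bibitem{BG} I. N. Baker and F. Gross, \emph{On factorizing entire functions}, Proc. London Math. Soc. (3) \textbf{18} (1968), 69--76.

\bibitem{BRS} A. M. Benini, P. J. Rippon and G. M. Stallard, \emph{Permutable entire functions and multiply connected wandering domains}, Adv. Math. \textbf{287} (2016), 451--462.

\bibitem{BH} W. Bergweiler and A. Hinkkanen, \emph{On semiconjugation of entire functions}, Math. Proc. Cambridge Philos. Soc. \textbf{126} (1999), 565--574.

\bibitem{DL} D. Dudko and M. Lyubich, \emph{Local connectivity of the Mandelbrot set at some satellite parameters of bounded type}, Geom. Funct. Anal. \textbf{33} (2023), 912--1047.

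\bibitem{Er} A. Eremenko, \emph{Some functional equations connected with the iteration of rational functions}, Leningrad Math. J. \textbf{1} (1990), 905--919.

\bibitem{ER} A. Eremenko and L. A. Rubel, \emph{The arithmetic of entire functions under composition}, Adv. Math. \textbf{124} (1996), 334--354.

\bibitem{ES} A. Eremenko and M. Sodin, \emph{The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory}, St. Petersburg Math. J. \textbf{3} (1992), 109--136.

\bibitem{Fatou} P. Fatou, \emph{Sur l'it\'eration analytique et les substitutions permutables}, J. Math. Pures Appl. (9) \textbf{2} (1923), 343--384.

\bibitem{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. \textbf{24} (1993), 137--178.

\bibitem{Ho} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, Boston, 1994.

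\bibitem{Julia} G. Julia, \emph{M\'emoire sur la permutabilit\'e des fractions rationnelles}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{39} (1922), 131--215.

\bibitem{Kj} B. Kjellberg, \emph{On the minimum modulus of entire functions of lower order less than one}, Math. Scand. \textbf{8} (1960), 189--197.

\bibitem{Ku} D. Kumar, \emph{A survey on permutable transcendental entire functions and their dynamics}, arXiv:2607.25882.

\bibitem{Ly} S. A. Lysenko, \emph{On the functional equation $f(p(z))=g(q(z))$, where $p$ and $q$ are ``generalized'' polynomials and $f$ and $g$ are meromorphic functions}, Izv. Math. \textbf{60} (1996), 963--984.

\bibitem{Ne} R. Nevanlinna, \emph{Analytic Functions}, Springer, Berlin, 1970.

\bibitem{Ng} T. W. Ng, \emph{Permutable entire functions and their Julia sets}, Math. Proc. Cambridge Philos. Soc. \textbf{131} (2001), 129--138.

\bibitem{Pak} F. Pakovich, \emph{On semiconjugate rational functions}, Geom. Funct. Anal. \textbf{26} (2016), 1217--1243.

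\bibitem{Ritt22} J. F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. \textbf{23} (1922), 51--66.

\bibitem{Ritt23} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. \textbf{25} (1923), 399--448.

\bibitem{ZD} J. H. Zheng and J. Ding, \emph{On the iterations and the argument distribution of meromorphic functions}, arXiv:1912.12005.

\bibitem{ZZ} J. H. Zheng and Z. Z. Zhou, \emph{Permutability of entire functions satisfying certain differential equations}, T\^ohoku Math. J. \textbf{40} (1988), 323--330.

\bibitem{ZM} M. E. Zieve and P. M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.

\end{thebibliography}
\end{document}
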